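\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corol}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\im}{Im}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Qb}{\overline{\Q}}
\newcommand{\Qi}{\Q_{\infty,\ell}}
\newcommand{\Fcal}{\mathcal{F}}
\newcommand{\Ccal}{\mathcal{C}}
\newcommand{\Kcal}{\mathcal{K}}
\newcommand{\lee}{\preccurlyeq}
\newcommand{\gee}{\succcurlyeq}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
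\newcommand{\sq}{\mathbf{1}_{\square}}

\title[Residual Galois representations over $\Z_\ell$-extensions]{Residual Galois representations of elliptic curves over cyclotomic $\Z_\ell$-extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Qi$ be the cyclotomic $\Z_\ell$-extension of $\Q$. To each prime $p$ we attach a set of at most sixteen primes. Suppose that $\ell$ is odd and outside this set, and that $p$ is large in terms of $\ell$. We show that an elliptic curve over $\Qi$ without complex multiplication whose mod $p$ representation is not surjective is isogenous to a curve over $\Q$ with the same property. Its mod $p$ image is then the full normaliser of a non-split Cartan subgroup. The main step is a theorem on points of arbitrary degree on $X_0(p)$ and on the Cartan modular curves: the N\'eron--Tate height of a non-CM point is shared almost equally among the Hecke eigenforms.
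\end{abstract}

\maketitle

\section{Introduction}

Let $E$ be an elliptic curve without complex multiplication over a subfield $K$ of $\Qb$. For every prime $p$, the $p$-torsion of $E$ gives a representation
\[
\bar\rho_{E,p}:\Gal(\Qb/K)\rightarrow \GL_2(\F_p).
\]
When $K$ is a number field, Serre \cite{ser72} proved that $\bar\rho_{E,p}$ is surjective for all large $p$, and asked whether the threshold can be chosen independently of $E$. Over $\Q$, the possible images are known.

\begin{thm}[\cite{maz78,ser81,bpr,lfl,fl}]\label{soa}
Let $E/\Q$ be an elliptic curve without complex multiplication, and let $p>37$. The image of $\bar\rho_{E,p}$ is either $\GL_2(\F_p)$ or the normaliser of a non-split Cartan subgroup.
\end{thm}

The proper subgroups of the normaliser were excluded by Le Fourn and Lemos \cite{lfl} for $p>1.4\times10^7$, and by Furio and Lombardo \cite{fl} in general. Very recently, Turcas \cite{tur} deduced a positive answer to Serre's question over every number field from the weak Bombieri--Lang conjecture. Proofs of that conjecture have been announced by Alp\"oge and a collaborator, and by OpenAI. The first announcement also states that, over a field of degree $d$, the image contains $\SL_2(\F_p)$ once $p$ exceeds an explicit multiple of $d^4$ (see \cite[\S1.4]{tur} and \cite[\S1]{bmv}). Our proofs do not use these announcements.

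A bound in terms of the degree says nothing over an infinite extension of $\Q$. The first such fields to consider are the cyclotomic $\Z_\ell$-extensions $\Qi$, whose Diophantine study goes back to Mazur \cite{maz72}. They do not always behave like number fields: Siksek and Visser \cite{sv} showed that the finiteness theorems of Siegel and Shafarevich fail over some of them. The theorems of Kato \cite{kato} and Rohrlich \cite{roh} control the $\Qi$-points of one modular curve at a time, but the layer in which they place these points grows with the level.

In this paper we bring the points down to $\Q$, except for a bounded number of primes $\ell$ for each $p$. For a newform $f$, let $K_f$ be its coefficient field. Consider the weight $2$ newforms on $\Gamma_0(N)$ that are fixed by the Fricke involution $w_N$. We say that $\ell$ is \emph{exceptional at level $N$} if fewer than one ninth of them satisfy
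\begin{equation}\label{small}
[K_f\cap\Q(\zeta_{\ell^\infty}):\Q]\le N^{1/9}.
\end{equation}
Let $\Sigma(p)$ be the set of primes that are exceptional at level $p$ or at level $p^2$.

\begin{thm}\label{main}
$(a)$ For every prime $p$, the set $\Sigma(p)$ has at most sixteen elements.

$(b)$ For every odd prime $\ell$ there is a constant $C(\ell)$ with the following property. Let $p>C(\ell)$ be a prime with $\ell\notin\Sigma(p)$, and let $E/\Qi$ be an elliptic curve without complex multiplication. If $\bar\rho_{E,p}$ is not surjective, then $E$ is isogenous over $\Qb$ to an elliptic curve $E_0/\Q$ for which $\bar\rho_{E_0,p}$ is not surjective.
\end{thm}

Thus, given any $k$ odd primes $\ell$, the conclusion of $(b)$ holds for every large $p$ over at least $k-16$ of the fields $\Qi$. Over those fields, Theorem \ref{soa} remains true.

\begin{corol}\label{maincor}
Let $\ell$ be an odd prime, let $p$ be large in terms of $\ell$, and suppose that $\ell\notin\Sigma(p)$. Let $E/\Qi$ be an elliptic curve without complex multiplication. Then the image of $\bar\rho_{E,p}$ is $\GL_2(\F_p)$ or the normaliser of a non-split Cartan subgroup. In particular, $E$ has no isogeny of degree $p$ over $\Qi$. If Serre's question has a positive answer over $\Q$, as has been announced, then $\bar\rho_{E,p}$ is surjective.
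\end{corol}

\begin{rem}
This falls short of a uniform bound over a single field $\Qi$. The set $\Sigma(p)$ depends on $p$, and we cannot show that a given $\ell$ belongs to only finitely many of these sets. Also, we use Siegel's lower bound for class numbers, so $C(\ell)$ is not effective.
\end{rem}

The main new ingredient is a statement about all algebraic points. Let $X$ be one of $X_0(p)$, $X_{\rm sp}(p)$ and $X_{\rm ns}(p)$. Put $N=p$ in the first case and $N=p^2$ in the other two. Let $\mu\sim N$ be the degree of $j:X\to X(1)$, and let $h(x)$ be the absolute logarithmic Weil height of $j(x)$. A point $x$ of $X$ gives a point of the jacobian, which has a component $x_f$ for each eigenform $f$ on $X$. We write $|x_f|^2$ for the N\'eron--Tate height of this component (see Section \ref{secheights}).

\begin{thm}\label{equi}
For all large $p$ and every point $x\in X(\Qb)$ that is neither a cusp nor a CM point,
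\[
\sum_f\Big|\,|x_f|^2-\frac{2h(x)}{\mu}\Big|\ll N^{-1/25}h(x)+\log p .
\]
The implied constant is absolute.
\end{thm}

The main terms add up to about $h(x)/6$. So if $x$ becomes torsion in a quotient of the jacobian of dimension at least $\delta N$, then $h(x)\ll_\delta\log p$, whatever the degree of $x$. This is a form of the method of Dem'janenko and Manin \cite{man} that is uniform in the level and in the degree.

\subsection{Plan of the proof of Theorem \ref{main}}

A counterexample gives a point $x$ of $X$ whose image in $X/w$ is defined over a layer of degree $d>1$, where $w$ is the natural involution of $X$. Mumford's inequality \cite{mum} says that two distinct points have an almost non-positive height pairing. In Section \ref{secheights} we prove it with an error $O(\log p/N)$. For earlier use of this inequality on $X_0(p)$, see Parent \cite{par}. In Section \ref{secorth} we use the functional equation of cusp forms to turn it into a two-sided bound. Two conjugates of $x$ are congruent at $\ell$, as in the work of Amoroso and Dvornicich \cite{ad}, and this forces $h(x)\ge N^{1/4-\varepsilon}$ for every $d>1$.

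Theorem \ref{equi} is proved in Section \ref{secequi}. The deviation of $|x_f|^2$ from its mean is essentially the pairing of $x$ with a Chow--Heegner point, as in quadratic Chabauty \cite{dlf}. We assemble these pairings into a cusp form. Like the series in \cite{gkz}, it is built from theta functions and Heegner divisors, and this lets us bound its Petersson norm.

We then apply Kato's theorem. If $d\le N^{6/25}$, a single character of order $\ell$ gives a contradiction (Section \ref{seclow}). If $d>N^{6/25}$, we average over conjugate characters, following Rohrlich \cite{roh}. For a positive proportion of the forms $f$, the component $x_f$ then comes from a lower layer, which contradicts Theorem \ref{equi} (Section \ref{sechigh}). Only this last step needs condition \eqref{small}.

Throughout, $p$ is large. We write $A\lee B$ if, for every $\varepsilon>0$, we have $A\le C_\varepsilon p^\varepsilon B$. This is only an upper bound, and $A$ may be negative. In Sections \ref{seclow} and \ref{sechigh}, constants may depend on $\ell$. We put $e(z)=e^{2\pi iz}$, and $\sq$ is the indicator function of the squares.

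\section{Correspondences on modular curves}\label{seccorr}

A non-cuspidal point of $X$ is an elliptic curve $E$ with a level structure. For $X_0(p)$ this is a line in $E[p]$, for $X_{\rm sp}(p)$ an ordered pair of distinct lines, and for $X_{\rm ns}(p)$ an embedding $\F_{p^2}\to\End(E[p])$. The involution $w$ is, respectively, the Atkin--Lehner involution, the exchange of the two lines, and the conjugation of $\F_{p^2}$. The genus $g$ of $X$ is asymptotic to $N/12$, and the genus $g^+$ of $X/w$ is asymptotic to $N/24$.

An isogeny between two points is \emph{compatible} if it maps each line into the corresponding line or, in the non-split case, if it is $\F_{p^2}$-linear on $p$-torsion. For every $n\ge1$, let $T_n$ be the correspondence that sends a point to the sum of the targets of its compatible isogenies of degree $n$. It is defined over $\Q$, has degree $\lee n$, and is the usual Hecke correspondence if $p\nmid n$. Composing with multiplication by $k$ shows that $T_{k^2n}-T_n$ is effective.

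\begin{lem}\label{forms}
The space $H^0(X,\Omega^1)$ has a basis $\Fcal$ of eigenvectors for $w$ and all the $T_n$, with distinct systems of real eigenvalues $w_f$, $a_f(n)$. The series
\[
F_f(z)=\sum_{n\ge1}a_f(n)e(nz)\qquad(f\in\Fcal)
\]
are pairwise orthogonal elements of $S_2(\Gamma_0(N))$, and $F_f|w_N=w_fF_f$. They are the newforms of level $N$ and, if $X=X_{\rm sp}(p)$, also the forms $G(z)\pm pG(pz)$ with $G$ a newform of level $p$.
\end{lem}

\begin{proof}
The isogenies that are compatible with every level structure on their target give a correspondence that factors through $X(1)$. It acts by zero on differentials. On $X_0(p)$, the remaining isogenies are injective on the line, and they define the classical operator $T_n$.

On $X_{\rm ns}(p)$, a compatible isogeny of degree divisible by $p$ kills $E[p]$, so $T_n$ acts by zero when $p\mid n$. The lemma then follows from the isogenies of Chen and de Smit--Edixhoven \cite{chen,dse}. These identify the jacobians of $X$ and $X/w$ with the new parts of $J_0(p^2)$ and $J_0^+(p^2)$. They respect $T_n$ for $p\nmid n$, by the Eichler--Shimura relation.

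Finally, $X_{\rm sp}(p)\simeq X_0(p^2)$, and $w$ corresponds to $w_{p^2}$. Let $\pi_1,\pi_2$ be the maps to $X_0(p)$ given by the two lines. Sorting isogenies by the line that they kill, we find that on the jacobian
\[
T_{pm}=\pi_1^*T_mw_p\pi_{2*}+\pi_2^*T_mw_p\pi_{1*}.
\]
This is zero on the new part. Let $G$ be a newform of level $p$, with $w_p$-eigenvalue $w_G=-a_G(p)$. Since $\pi_{i*}\pi_i^*=p$ and $\pi_{1*}\pi_2^*=\pi_{2*}\pi_1^*=-1$, the eigenvalue of $T_{pm}$ on $f=(\pi_1^*\pm\pi_2^*)G$ is $(\pm p-1)w_Ga_G(m)$. Hence $F_f(z)=G(z)\pm pw_GG(pz)$, which has $w_{p^2}$-eigenvalue $\pm1=w_f$.
\end{proof}

Write $\|\Phi\|^2=\int_{Y_0(N)}|\Phi(s+it)|^2\,ds\,dt$. By Deligne's bound and the estimates of Hoffstein and Lockhart \cite{hl},
\begin{equation}\label{norms}
N\lee\|F_f\|^2\lee N .
\end{equation}
For every $A>0$, the relation $F_f|w_N=w_fF_f$ reads $F_f(i/A)=-w_f(A^2/N)F_f(iA/N)$. If $J$ is the jacobian of $X$, we therefore have the following identity in $\End(J)\otimes\R$:
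\begin{equation}\label{FE}
\sum_{n\ge1}e^{-2\pi n/A}\,T_n+\frac{A^2}{N}\sum_{n\ge1}e^{-2\pi nA/N}\,wT_n=0 .
\end{equation}
What matters for us is that all its coefficients are positive.

\section{N\'eron--Tate heights}\label{secheights}

Let $V=J(\Qb)\otimes\R$. We normalise the N\'eron--Tate pairing $\pair{\cdot}{\cdot}$ on $V$ to be minus the absolute arithmetic intersection pairing on divisors of degree zero. A divisor $Z$ on $X$ is viewed as an element of $V$ by subtracting $\deg Z$ times a cusp. By the Manin--Drinfeld theorem, this does not depend on the cusp, and it commutes with $w$, the $T_n$ and the Galois action. Lemma \ref{forms} gives an orthogonal decomposition $V=\bigoplus_{f\in\Fcal}V_f$, and $y_f$ denotes the component of $y$ in $V_f$.

The quadratic form $y\mapsto|y_f|^2$ is the canonical height of a nef symmetric $\R$-line bundle on $J$. Its restriction to $X$ has degree $2$, and we let $\theta_f\in V$ be the class of this restriction. For distinct $y,y'\in X(\Qb)$, let $i(y,y')\ge0$ be their intersection number on the smooth model of $X$ over $\Z[1/p]$, divided by the degree of a field of definition.

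\begin{prop}\label{heights}
For all distinct $y,y'\in X(\Qb)$ we have
\begin{gather}
\pair{y}{y'}+i(y,y')\le\frac{h(y)+h(y')}{\mu}+O\Big(\frac{\log p}{N}\Big),\label{mumford}\\
\sum_{f\in\Fcal}\Big|\,|y_f|^2-\frac{2h(y)}{\mu}+\pair{\theta_f}{y}\Big|\ll\log p,\label{quadratic}\\
|y|^2\ll h(y)+\log p.\label{upper}
\end{gather}
\end{prop}

For a place $v$ of $\Q$, let $m_v$ be the probability measure on the analytification of $X$ at $v$ given by the curvature of $\mu^{-1}j^*\mathcal O(1)$, with its Weil metric. It is supported above the circle $|j|=1$ if $v=\infty$, and above the Gauss point otherwise. Let $G_v(y,y')$ be the Green function of $m_v$. It behaves like $-\log|y-y'|_v$ near the diagonal and has integral zero against $m_v$. Let $\nu_{f,v}$ be the curvature of the canonically metrised bundle on $X$ that defines $|y_f|^2$. This is a positive measure of mass $2$. Put $\nu_v=\sum_f\nu_{f,v}$.

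At a prime $v\ne p$, the function $G_v$ is the local intersection number, and $\nu_{f,v}=2m_v$. The two other places are dealt with by the following lemma, which is proved in Appendix \ref{appa}.

\begin{lem}\label{green}
There is an absolute constant $C$ such that, for $v\in\{p,\infty\}$ and all $y,y'$,
\[
G_v(y,y')\ge-C\,\frac{\log p}{N}\qquad\text{and}\qquad\int G_v(y,\cdot)\,d\nu_v\le C\log p .
\]
\end{lem}

\begin{proof}[Proof of Proposition \ref{heights}]
The bundle $\mathcal O(1)$ with its Weil metric has arithmetic self-intersection zero. By the Hodge index theorem, in the form given by Zhang \cite{zha}, the sum over $v$ of the Galois averages of $G_v(y,y')$ is therefore $(h(y)+h(y'))/\mu-\pair{y}{y'}$. This gives \eqref{mumford}.

Let $U_f(y)$ be the sum over $v$ of the Galois averages of $\int G_v(y,\cdot)\,d\nu_{f,v}$. The function $|y_f|^2+U_f(y)-2h(y)/\mu$ is the height attached to a bundle of degree zero with flat metrics and class $\theta_f$. So it equals $-\pair{\theta_f}{y}$ plus a constant. Evaluating at a cusp $c$ shows that the constant is $U_f(c)$. By Lemma \ref{green}, each $U_f(y)$ is at least $-4C\log p/N$, and $\sum_fU_f(y)\le2C\log p$. Hence $\sum_f|U_f(y)|\ll\log p$ for every $y$, including $c$. This proves \eqref{quadratic}.

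By adjunction, $\sum_f\theta_f$ is the image in $V$ of the canonical class. By the Hurwitz formula, this is $-\sum_zc_zz$, where $z$ runs over the elliptic points of $X$ and $c_z\in\{1/2,2/3\}$. There are at most four such points, and they have bounded height. So \eqref{quadratic} and \eqref{mumford} give $|y|^2\le\frac23|y|^2+O(h(y)+\log p)$, which is \eqref{upper}.
\end{proof}

\section{Almost orthogonality of non-isogenous points}\label{secorth}

For $x\in X(\Qb)$, put $x^+=(x+wx)/2\in V$.

\begin{prop}\label{orth}
Let $x,y\in X(\Qb)$ be non-cuspidal non-CM points with $h(x)=h(y)$. Put $H=h(x)+\log p$ and $B(n)=\pair{x^+}{T_ny^+}$, and let $1\le M\le N$.

$(1)$ If the elliptic curves underlying $x$ and $y$ are not isogenous, then
\[
\sum_{n\le M}|B(n)|\lee H\big(M^{1/2}N^{-1/4}+M^2N^{-1}\big).
\]

$(2)$ If $x=y$, then
\[
\sum_{n\le M}|B(n)|\lee H\big(M^{1/2}+M^{3/2}N^{-1/2}\big).
\]
\end{prop}

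\begin{proof}
For $1\le A\le N$, identity \eqref{FE} gives
\begin{equation}\label{FEB}
\sum_{n\ge1}\Big(e^{-2\pi n/A}+\frac{A^2}{N}e^{-2\pi nA/N}\Big)B(n)=0.
\end{equation}
By \eqref{upper} we have $|B(n)|\ll n^2H$, so the terms with $n>N^2$ are negligible. Let $n\le N^2$. We have $2B(n)=\pair{x}{T_n(y+wy)}$. By Faltings' estimate for the variation of the height under isogeny, the points of $T_n(y+wy)$ have height $\ll H$.

In case $(1)$, none of these points is $x$, so \eqref{mumford} gives $B(n)\lee nH/N$. The positive terms of \eqref{FEB} then add up to $\lee H(1+A^2/N)$. The negative terms have the same total size. Hence
\[
\sum_{n\le A}|B(n)|\lee H(1+A^2/N),
\]
which proves $(1)$ when $M\ge\sqrt N$. Now let $M<\sqrt N$, and put $K=\lfloor(\sqrt N/M)^{1/2}\rfloor$. As $T_{k^2n}-T_n$ is effective, \eqref{mumford} also gives $B(k^2n)-B(n)\lee k^2nH/N$. Therefore
\[
|B(n)|\lee|B(k^2n)|+k^2nH/N .
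\]
Sum this over $k\le K$ and $n\le M$. Each integer $m\le\sqrt N$ occurs $\lee1$ times as $k^2n$, so $K\sum_{n\le M}|B(n)|\lee H$. This completes the proof of $(1)$.

In case $(2)$, the point $x$ occurs in $T_nx$ only when $n$ is a square, and in $T_nwx$ only when $N\mid n$. It then occurs with multiplicity one, because $x$ has no complex multiplication. Thus $B(n)\lee H(\sq(n)+n/N)$. The positive terms of \eqref{FEB} now add up to $\lee H(A^{1/2}+A^{3/2}N^{-1/2})$, and we take $A=M$.
\end{proof}

\section{Equidistribution of the height among the eigenforms}\label{secequi}

In this section, $x$ is as in Theorem \ref{equi} and $H=h(x)+\log p$. Consider the cusp form
\[
\Psi=\sum_{f\in\Fcal}\pair{\theta_f}{x}F_f\in S_2(\Gamma_0(N)).
\]

\begin{prop}\label{petersson}
We have $\|\Psi\|^2\lee H^2N^{-1/12}$.
\end{prop}

We first deduce the theorem from this proposition.

\begin{proof}[Proof of Theorem \ref{equi}]
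The $F_f$ are orthogonal, so \eqref{norms} and the Cauchy--Schwarz inequality give $\sum_f|\pair{\theta_f}{x}|\lee\|\Psi\|\lee HN^{-1/24}$. Now apply \eqref{quadratic}.
\end{proof}

By \eqref{quadratic} and \eqref{upper} we have $\sum_f|\pair{\theta_f}{x}|\ll H$. So the $n$-th coefficients of $\Psi$ and of $\Psi|w_N$ are $\ll n^2H$. We use this without further comment to discard exponentially small tails.

\subsection{The coefficients of $\Psi$}
For a non-cuspidal point $y$, let $\End(y)$ be its ring of compatible endomorphisms, and let $\Aut(y)$ be the group of units of this ring. We define two families of effective $\Q$-divisors, both defined over $\Q$.
\begin{itemize}
\item Let $m\le4N^{3/2}$. If $p^2\nmid m$, the multiplicity of $y$ in $Z(m)$ is the number of embeddings into $\End(y)$ of the quadratic order of discriminant $-m$, divided by $\#\Aut(y)$. We put $Z(m)=0$ if $p^2\mid m$ or if $-m$ is not a discriminant.
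\item Let $m<N/4$. The multiplicity of $y$ in $Z'(m)$ is the number of compatible isogenies $y\to wy$ of degree $m$, divided by $\#\Aut(y)$.
\end{itemize}

\begin{lem}\label{fixed}
$(1)$ For $n\le N^{3/2}$ and $m<N/4$, the following equalities hold in $V$:
\[
\sum_fa_f(n)\theta_f=-\sum_{b^2<4n}Z(4n-b^2),\qquad\sum_fw_fa_f(m)\theta_f=-Z'(m).
\]

$(2)$ We have $\deg Z(m)\lee\sqrt m$ and $\deg Z'(m)\lee\sqrt{Nm}$. These divisors are supported on CM points of height $\lee1$, with multiplicities between $1/6$ and $1$.

$(3)$ The indices $m$ for which a given point $y$ occurs in $Z(m)$ are square multiples of the least one. For $k<p$ and $k^2m$ in the above range, $Z(k^2m)-Z(m)$ is effective. The same holds for $Z'$.
\end{lem}

\begin{proof}
Let $T$ be $T_n$ or $wT_m$. Modulo fibres above cusps, the divisor $T$ on $X\times X$ has height $-\pair{y}{Ty'}$. So each left-hand side in $(1)$ is minus the class in $V$ of the intersection of $T$ with the diagonal.

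We compute this intersection as in the Kronecker--Hurwitz relation. Away from the cusps, the branches of $T$ through $(y,y)$ correspond to compatible isogenies modulo $\Aut(y)$. Each branch other than the diagonal meets the diagonal transversally. Compatible endomorphisms of degree $n$ and trace $b$, with $b^2<4n$, correspond to embeddings of the order of discriminant $b^2-4n$. If $n=k^2$, the diagonal is itself a component of $T_n$. Its self-intersection has class $\sum c_zz$, in the notation of the proof of Proposition \ref{heights}. This is exactly the contribution to $\sum_bZ(4n-b^2)$ of the endomorphisms $k\alpha$, with $\alpha\ne\pm1$ an automorphism.

The case $p^2\mid4n-b^2$ arises only for the Cartan curves. A compatible endomorphism is then scalar on $E[p]$, so it is compatible with every level structure. Such endomorphisms contribute a pull-back from $X(1)$, which is zero in $V$. This proves $(1)$.

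An endomorphism that is not scalar on $E[p]$ is compatible with at most two level structures. The bound for $\deg Z(m)$ therefore follows from the usual upper bound for class numbers.

On $X_0(p)$, a compatible isogeny $y\to wy$ of degree $m$ gives an endomorphism of $E$ of degree $pm$ that is nilpotent on $E[p]$, and this endomorphism determines the line. On a Cartan curve, such an isogeny is an endomorphism of degree $m$ that exchanges the two lines or is $\F_{p^2}$-antilinear, and it does so for $O(p)$ level structures. In both cases the trace is divisible by $p$. It is then zero, because $m<N/4$. This gives the bound for $\deg Z'(m)$, and shows that the relevant isogenies $y\to wy$ are the multiples of a single one. The statements on multiplicities and $(3)$ follow. Finally, Siegel's theorem implies that a singular modulus of discriminant $-D$ has height $\ll_\varepsilon D^\varepsilon$.
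\end{proof}

Put $\psi(m)=-\pair{Z(m)}{x}$ and $\psi'(m)=-\pair{Z'(m)}{x}$. In the ranges of Lemma \ref{fixed}, the $n$-th coefficient of $\Psi$ is $\sum_b\psi(4n-b^2)$, and the $m$-th coefficient of $\Psi|w_N$ is $\psi'(m)$. Since $x$ is not a CM point, \eqref{mumford} gives
\begin{equation}\label{onesided}
-\psi(m)\lee\frac{\sqrt m\,H}{N},\qquad-\psi'(m)\lee\frac{\sqrt{Nm}\,H}{N}.
\end{equation}

\begin{lem}\label{L1}
We have
\begin{align*}
\sum_{m\le M}|\psi(m)|&\lee H\big(M^{1/2}N^{-1/3}+M^{3/2}N^{-1}\big)&&(1\le M\le N^{11/10}),\\
\sum_{m\le M}|\psi'(m)|&\lee H\big(M^{1/2}N^{-1/6}+M^{3/2}N^{-1/2}\big)&&(1\le M\le N^{3/4}).
\end{align*}
\end{lem}

\begin{proof}
Let $N^{1/4}\le A\le N^{11/10}$. Up to a negligible error, the identity $\Psi(i/A)+(A^2/N)(\Psi|w_N)(iA/N)=0$ reads
\[
\sum_mW(m)\psi(m)+\frac{A^2}{N}\sum_me^{-2\pi mA/N}\psi'(m)=0,
\]
where
\[
W(m)=\sum_{b\equiv m\ (2)}e^{-\pi(m+b^2)/2A}\asymp\sqrt A\,e^{-\pi m/2A}.
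\]
By \eqref{onesided}, the negative terms have total size $\lee H(A^2/N+\sqrt A)$. So do the positive terms. Therefore
\[
\sum_{m\le A}|\psi(m)|\lee H\Big(1+\frac{A^{3/2}}{N}\Big),\qquad\sum_{m\le N/A}|\psi'(m)|\lee H\Big(1+\frac{(N/A)^{3/2}}{\sqrt N}\Big).
\]
This proves the first bound for $M\ge N^{2/3}$, and the second for $M\ge N^{1/3}$.

For smaller $M$ we argue as in Proposition \ref{orth}. By Lemma \ref{fixed}~$(3)$ and \eqref{mumford}, we have $|\psi(m)|\lee|\psi(k^2m)|+k\sqrt mH/N$. We sum this over $m\le M$ and $k\le(N^{2/3}/M)^{1/2}$. The same argument applies to $\psi'$, with $k\le(N^{1/3}/M)^{1/2}$.
\end{proof}

We next need the isogeny estimates of Gaudron and R\'emond \cite{gr}, in the form given by Le Fourn \cite[Theorem 5.2]{lf}. Suppose that a non-CM elliptic curve over a field of degree $d$ has mod $p$ image in a Borel subgroup or in the normaliser of a Cartan subgroup. If $h_F$ is its stable Faltings height, then $p$ in the first case, and $p^2$ in the second, is $\ll d^2(\max(1,h_F)+\log d)^2$. For $d=[\Q(x):\Q]$, this gives $dH\gg\sqrt N$.

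Let $\bar x\in V$ be the average of the $d$ conjugates of $x$. By \eqref{mumford} and \eqref{upper},
\begin{equation}\label{average}
|\bar x|^2\ll\frac Hd+\frac HN\ll H^2N^{-1/2}.
\end{equation}

\begin{lem}\label{L2}
With sums over $M/2<m\le M$, we have
\begin{align*}
\sum\psi(m)^2&\lee H^2M^{1/2}\big(N^{-1/2}+M^{3/2}N^{-7/4}\big)&&(1\le M\le N^{11/10}),\\
\sum\psi'(m)^2&\lee H^2M\big(N^{-1/6}+MN^{-3/4}\big)&&(1\le M\le N^{3/4}).
\end{align*}
\end{lem}

\begin{proof}
We treat the two families together. Write $Z$ and $\psi$ for either of them, and put $\kappa=\sqrt M$ for the first and $\kappa=\sqrt{NM}$ for the second. Let
\[
S_1=\sum|\psi(m)|,\qquad S_2=\sum\psi(m)^2,\qquad Y=\sum|\psi(m)|\,Z(m).
\]
There are $\lee\kappa\sqrt{m_0/M}$ points whose least index is $m_0$. Each of them occurs for $\ll\sqrt{M/m_0}$ indices $m\le M$. By the Cauchy--Schwarz inequality, the squares of the multiplicities of $Y$ therefore add up to $\lee\kappa S_2$. Moreover, $\deg Y\lee\kappa S_1$. Since $Y$ is effective, \eqref{mumford} and \eqref{upper} give
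\[
|Y|^2\lee\kappa S_2+\kappa^2S_1^2/N .
\]
The divisor $Y$ is defined over $\Q$, so $\pair{Y}{x}=\pair{Y}{\bar x}$. By \eqref{onesided}, we get
\[
S_2\lee|\bar x|\,|Y|+\kappa S_1H/N.
\]
Together with \eqref{average}, these two bounds give
\[
S_2\lee\kappa\big(H^2N^{-1/2}+S_1HN^{-3/4}\big).
\]
Inserting Lemma \ref{L1} proves the first bound, and also the second when $M\ge N^{1/3}$. When $M<N^{1/3}$, the second bound follows from $S_2\le S_1^2\lee H^2MN^{-1/3}$.
\end{proof}

\subsection{The Petersson norm of $\Psi$}
For $z=s+it$ in the upper half-plane, put $\eta(z)=\max_{\gamma\in\SL_2(\Z)}\im\gamma z$.

\begin{proof}[Proof of Proposition \ref{petersson}]
The cusps of $X_0(N)$ other than $0$ and $\infty$ have width one. (They exist only when $N=p^2$.) Let $\Omega$ be the complement in $Y_0(N)$ of the neighbourhoods $\eta>2$ of these cusps. It is stable under $w_N$. By the Fourier expansion at such a cusp, the mass of $\Psi$ on $\eta>2$ is at most a constant times its mass on $1<\eta<2$. It is therefore enough to bound the mass of $\Psi$ on $\Omega$.

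We claim that, for an absolute constant $c>0$, the set $\Omega$ is covered by the images of
\[
\Omega_1=\{0\le s\le1,\ t\ge N^{-2/3}\},\qquad w_N\Omega_1,\qquad\Omega_2=\{0\le s\le1,\ t\ge c/N,\ \eta\le N^{1/3}\}.
\]
Let $z\in\Omega$ lie outside the first two images. Then $\eta(z)\le N^{1/3}$, since the cusp $0$ has width $N$. Write $w_Nz=\gamma z_0$, with $\gamma\in\SL_2(\Z)$ and $z_0$ in the standard fundamental domain. The cusp $\gamma\infty$ is not equivalent to $\infty$. If it is equivalent to $0$, then $z$ has a representative with $t=\im z_0/N$. Otherwise $\im z_0\le2$ and $\gamma0$ is equivalent to $0$, so $z$ has a representative with $t=\im(-1/z_0)/N$. This proves the claim.

By Parseval's identity, the Cauchy--Schwarz inequality in $b$, and Lemma \ref{L2}, the mass on $\Omega_1$ is
\[
\ll\sum_n\frac{e^{-4\pi nN^{-2/3}}}{n}\Big(\sum_b\psi(4n-b^2)\Big)^2\lee\sum_m\psi(m)^2e^{-\pi mN^{-2/3}}\lee H^2N^{-1/6}.
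\]
In the same way, the mass on $w_N\Omega_1$ is
\[
\ll\sum_m\frac{\psi'(m)^2}{m}\,e^{-4\pi mN^{-2/3}}\lee H^2N^{-1/12}.
\]
On $\Omega_2$ we have $\Psi=\vartheta_0\varphi_0+\vartheta_1\varphi_1$ up to a negligible error, where
\[
\vartheta_a(z)=\sum_{b\equiv a\ (2)}e(b^2z/4),\qquad\varphi_a(z)=\sum_{\substack{m\le N^{11/10}\\m\equiv-a\ (4)}}\psi(m)e(mz/4).
\]
The function $t^{1/2}(|\vartheta_0|^2+|\vartheta_1|^2)$ is invariant under $\SL_2(\Z)$. It is therefore $\ll\eta^{1/2}$, which is at most $N^{1/6}$ on $\Omega_2$. We insert this bound and then extend the integral to the whole strip $t\ge c/N$. By Lemma \ref{L2}, the mass on $\Omega_2$ is
\[
\ll N^{1/6}\sum_m\psi(m)^2\int_{c/N}^\infty e^{-\pi mt}\frac{dt}{\sqrt t}\ll N^{1/6}\sum_m\frac{\psi(m)^2}{\sqrt m}\,e^{-cm/N}\lee H^2N^{1/6-1/4}.\qedhere
\]
\end{proof}

\section{The low layers of the tower}\label{seclow}

Fix an odd prime $\ell$, and let $p$ be large in terms of $\ell$. In this section and the next we consider the following situation.
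\begin{itemize}
\item[$(*)$] The field $F\subset\Qi$ has finite degree $d>1$. The point $x\in X(\Qb)$ is neither a cusp nor a CM point. Its image in $X/w$ is defined over $F$, and $j(x)$ generates $F$. The $d$ conjugates of $j(x)$ belong to pairwise non-isogenous elliptic curves.
\end{itemize}
Put $u=x^+\in J(F)\otimes\R$ and $H=h(x)+\log p$. Let $\Fcal^+$ be the set of $f\in\Fcal$ with $w_f=1$. The aim of this section is the following result.

\begin{prop}\label{low}
In situation $(*)$ we have $d>N^{6/25}$.
\end{prop}

The first step holds for every $d$.

\begin{lem}\label{large}
In situation $(*)$ we have $h(x)\gee N^{1/4}$ and $|u|^2\asymp H$. Moreover,
\begin{equation}\label{spread}
\sum_{f\in\Fcal^+}\Big|\,|u_f|^2-\frac{|u|^2}{g^+}\Big|\ll HN^{-1/25}.
\end{equation}
\end{lem}

\begin{proof}
The field $F$ lies in $\Q(\zeta_{\ell d})$. Choose $\tau\in\Gal(\Qb/\Q)$ with $\tau(\zeta_{\ell d})=\zeta_\ell\zeta_{\ell d}$. It acts non-trivially on $F$, and trivially on $\Z[\zeta_{\ell d}]/(1-\zeta_\ell)$. So the images of $x$ and $\tau x$ in the smooth model of $X/w$ are congruent modulo $1-\zeta_\ell$. By the projection formula, \eqref{mumford} and Proposition \ref{orth}~$(1)$ with $M=1$,
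\[
\frac{\log\ell}{\ell-1}\le i(x,\tau x)+i(x,w\tau x)\le-2\pair{u}{\tau u}+O(H/N)\lee HN^{-1/4}.
\]
This proves the first assertion. The others follow from Theorem \ref{equi}, since $u_f=x_f$ for $f\in\Fcal^+$ and $u_f=0$ otherwise.
\end{proof}

Let $\chi$ be a non-trivial character of $\Gal(F/\Q)$. We view it as an even Dirichlet character of conductor $q$, with Gauss sum $\mathfrak g(\chi)$. For $f\in\Fcal^+$, the functional equation gives
\begin{equation}\label{AFE}
L(F_f\otimes\chi,1)=\sum_{n\ge1}\big(\chi(n)+\omega_\chi\bar\chi(n)\big)\frac{a_f(n)}{n}\,e^{-2\pi n/q\sqrt N},\qquad\omega_\chi=-\chi(N)\frac{\mathfrak g(\chi)^2}{q}.
\end{equation}
If $F_f$ is old, this value is a multiple of the corresponding value for the underlying newform. Kato's theorem \cite[Theorem 14.2 and Corollary 14.3]{kato} therefore implies the following.

\begin{thm}[Kato]\label{katothm}
Let $f\in\Fcal^+$. If $L(F_f\otimes\chi,1)\ne0$, then neither $\chi$ nor $\bar\chi$ occurs in the $f$-component of $J(F)\otimes\C$.
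\end{thm}

\begin{proof}[Proof of Proposition \ref{low}]
Suppose that $d\le N^{6/25}$. For $\tau\in\Gal(F/\Q)$, put $B_\tau(n)=\pair{u}{T_n\tau u}$. We first show that, for every fixed $c>0$,
\begin{equation}\label{errors}
\sum_{n\ge1}\frac{e^{-cn/\sqrt N}}{n}\Big(\big|B_1(n)-\sq(n)|u|^2\big|+\sum_{\tau\ne1}|B_\tau(n)|\Big)=o(H).
\end{equation}
By Proposition \ref{orth}~$(1)$, the terms with $\tau\ne1$ contribute $\lee dHN^{-1/4}\le HN^{-1/100}$. By Proposition \ref{orth}~$(2)$, the terms with $\tau=1$ and $n>N^{1/100}$ contribute $\lee HN^{-1/200}$.

For $n\le N^{1/100}$, the Lefschetz formula gives
\[
\Big|\sum_{f\in\Fcal^+}a_f(n)-\sq(n)g^+\Big|\lee n\sqrt N .
\]
Indeed, the non-cuspidal fixed points of $T_n$ and $wT_n$ are counted by Lemma \ref{fixed}, and each of the $O(\sqrt N)$ cusps contributes $\lee n$. Since $B_1(n)=\sum_fa_f(n)|u_f|^2$, it follows from \eqref{spread} and Deligne's bound that
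\[
\big|B_1(n)-\sq(n)|u|^2\big|\lee H\big(\sqrt n\,N^{-1/25}+nN^{-1/2}\big).
\]
This proves \eqref{errors}.

Now fix a character $\chi$ of order $\ell$ and conductor $\ell^2$, and a prime $r\ne\ell$ with $\chi(r)\ne1$. Neither depends on $p$, and $\chi(r)$ is not real because $\ell$ is odd. Let $\mathcal L$ be the operator obtained from the right-hand side of \eqref{AFE} by replacing $a_f(n)$ with $T_n$. Theorem \ref{katothm} says that
\[
\sum_\tau\bar\chi(\tau)\,\mathcal L\,\tau u=0 .
\]
We pair this equality with $u$, and then with $T_ru$. In the second case we use $T_rT_n=T_{rn}+rT_{n/r}$, where the last term is present only if $r\mid n$. By \eqref{errors} and $|u|^2\asymp H$, we obtain
\begin{align*}
L(2,\chi^2)+\omega_\chi L(2,\bar\chi^2)&=o(1),\\
\chi(r)L(2,\chi^2)+\omega_\chi\bar\chi(r)L(2,\bar\chi^2)&=o(1).
\end{align*}
Hence $(\chi(r)-\bar\chi(r))L(2,\chi^2)=o(1)$. The left-hand side is non-zero and independent of $p$, which is a contradiction.
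\end{proof}

\section{The high layers and end of the proof of Theorem \ref{main}}\label{sechigh}

\begin{prop}\label{high}
If $\ell$ is not exceptional at level $N$ and $p$ is large in terms of $\ell$, then situation $(*)$ does not occur.
\end{prop}

We need to know that most forms satisfying \eqref{small} have no vanishing twist in a given high layer. We use the large sieve inequality
\begin{equation}\label{sieve}
\sum_{f\in\Fcal}\frac{1}{\|F_f\|^2}\Big|\sum_{n\le M}c_n\frac{a_f(n)}{\sqrt n}\Big|^2\ll\Big(1+\frac MN\Big)\sum_{n\le M}|c_n|^2 .
\end{equation}
It follows by duality from Parseval's identity, since the strip $0\le s\le1$, $t\ge1/M$ covers each point of $Y_0(N)$ at most $O(1+M/N)$ times \cite[Lemma 2.10]{iwa}.

\begin{lem}\label{nonvanishing}
Let $q\gg N^{6/25}$ be a power of $\ell$. Among the newforms $f\in\Fcal^+$ that satisfy \eqref{small}, only $o(N)$ have $L(F_f\otimes\chi,1)=0$ for some character $\chi$ of $\Gal(\Qi/\Q)$ of conductor $q$. This holds uniformly in $q$.
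\end{lem}

\begin{proof}
Let $\lambda$ be the least power of $\ell$ with $\lambda\ge\ell N^{1/9}$. If $f$ satisfies \eqref{small}, then $K_f\cap\Q(\zeta_{\ell^\infty})\subseteq\Q(\zeta_\lambda)$. Divide the characters of conductor $q$ into the classes
\[
\Ccal=\{\chi^a:a\equiv1\ (\mathrm{mod}\ \lambda)\}.
\]
There are fewer than $\lambda$ classes, and the characters in one class are conjugate over $K_f$. By Shimura's theorem \cite{shi}, if $L(F_f\otimes\chi,1)$ vanishes for one $\chi\in\Ccal$, then it vanishes for all of them.

Let $\Kcal$ be the group of $n\in(\Z/q\Z)^\times$ with $n^{\ell-1}\equiv1\pmod{q/\lambda}$. It is the kernel of $\chi^\lambda$, and it has order $(\ell-1)\lambda$. The average of the characters in the class of $\chi$ is equal to $\chi$ on $\Kcal$ and to zero elsewhere. So the average of \eqref{AFE} over $\Ccal$ is
\begin{equation}\label{averaged}
\sum_{n\ge1}\big(\chi(n)\mathbf 1_\Kcal(n)+c_\Ccal(n)\big)\frac{a_f(n)}{n}\,e^{-2\pi n/q\sqrt N}.
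\end{equation}
Here $c_\Ccal(n)=0$ if $\ell\mid n$, and otherwise
\[
c_\Ccal(n)=-\frac1q\sum_{k\in\Kcal}\chi(k)\,S(1,knN^{-1};q).
\]
These Kloosterman sums have modulus at most $2\sqrt q$. Different classes give different characters of $\Kcal$, so Parseval's identity yields $\sum_\Ccal|c_\Ccal(n)|^2\ll\lambda^2/q$.

Consider the terms of \eqref{averaged} that come from $\chi(n)\mathbf 1_\Kcal(n)$ with $n<q/\lambda$. There are $\ell-1$ of them. The term $n=1$ is $1+o(1)$. The others have $n^{\ell-1}>q/\lambda$, so they are $o(1)$ by Deligne's bound. Let $R_\Ccal(f)$ be the sum of all the remaining terms. If \eqref{averaged} vanishes, then $|R_\Ccal(f)|\ge1/2$.

Let $R_{\Ccal,M}(f)$ be the part of $R_\Ccal(f)$ with $M\le n<2M$. This range contains $\ll M\lambda/q$ integers $n\ge q/\lambda$ that lie in $\Kcal$. By \eqref{sieve} and \eqref{norms},
\[
\sum_\Ccal\sum_f|R_{\Ccal,M}(f)|^2\lee(N+M)\,\frac{\lambda^2}{q}\,e^{-4\pi M/q\sqrt N}.
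\]
We sum over powers of two $M$ using Minkowski's inequality. The number of forms to be counted is therefore
\[
\lee\frac{\lambda^2}{q}\big(N+q\sqrt N\big)\ll N^{1+2/9-6/25}+N^{1/2+2/9},
\]
and $2/9<6/25$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{high}]
By Proposition \ref{low}, we have $d>N^{6/25}$. Let $\Gamma$ be the subgroup of order $\ell^3$ of $\Gal(F/\Q)$. The characters of $\Gal(F/\Q)$ that are non-trivial on $\Gamma$ have conductor $\ell d$, $d$ or $d/\ell$. Let $\mathcal A$ be the set of $f\in\Fcal^+$ such that $L(F_f\otimes\chi,1)\ne0$ for all of these characters.

Only $O(\sqrt N)$ forms in $\Fcal^+$ are old. Since $\ell$ is not exceptional, Lemma \ref{nonvanishing} gives $\#\mathcal A\ge(1/9-o(1))g^+$. By \eqref{spread},
\[
\sum_{f\in\mathcal A}|u_f|^2\ge\Big(\frac19-o(1)\Big)|u|^2 .
\]
On the other hand, Theorem \ref{katothm} shows that $u_f$ is fixed by $\Gamma$ for every $f\in\mathcal A$. Using \eqref{mumford}, we find
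\[
\sum_{f\in\mathcal A}|u_f|^2\le\Big|\frac{1}{\ell^3}\sum_{\tau\in\Gamma}\tau u\Big|^2\le\frac{|u|^2}{27}+O\Big(\frac HN\Big).
\]
As $|u|^2\asymp H$, the two inequalities are incompatible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
$(a)$ Suppose that nine primes are exceptional at level $N$. For each of them, \eqref{small} holds for fewer than one ninth of the forms. So there is a form $f$ for which it fails at all nine primes. The nine fields $K_f\cap\Q(\zeta_{\ell^\infty})$ are linearly disjoint, so $[K_f:\Q]>N$. This is impossible, since $[K_f:\Q]$ is at most the genus of $X_0(N)$. Each of the levels $p$ and $p^2$ thus contributes at most eight primes to $\Sigma(p)$.

$(b)$ Among the elliptic curves that are isogenous to $E$ over $\Qb$ and have $j$-invariant in $\Qi$, choose one, $E_0$, for which $F=\Q(j(E_0))$ has least degree. Take a model of $E_0$ over $F$.

We claim that the conjugates of $E_0$ are pairwise non-isogenous. The argument is that of Elkies \cite{elk}. Suppose that some $\tau\ne1$ in $\Gal(F/\Q)$ preserves the isogeny class of $E_0$, and let $F'$ be its fixed field. The isogeny class is the vertex set of a restricted product of trees, one for each prime, and $\Gal(\Qb/F')$ acts on each tree. The orbit of $E_0$ in each tree has odd size. The centre of its convex hull is therefore a fixed vertex, or an edge that is not inverted. So there is a fixed vertex in every tree, and hence a curve in the isogeny class with $j$-invariant in $F'$. This contradicts the choice of $E_0$.

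A quadratic twist of $E_0$ is isogenous to $E$ over $\Qi$. For $p\ge5$, surjectivity mod $p$ is unaffected by isogenies and quadratic twists. So $\bar\rho_{E_0,p}$ is not surjective over $\Qi$. It is not surjective over $F$ either. Otherwise its image over the abelian extension $\Qi$ would contain $\SL_2(\F_p)$, and this image has surjective determinant because $p\ne\ell$.

Since $p$ is unramified in $F$, the projective image of inertia at $p$ contains an element of order at least $(p-1)/4$ \cite[\S8.4]{ser81}. This excludes the exceptional subgroups of $\GL_2(\F_p)$. The image therefore lies in a Borel subgroup or in the normaliser of a Cartan subgroup. If $F\ne\Q$, we are in situation $(*)$ for one of the three curves $X$, which contradicts Proposition \ref{high}. Hence $F=\Q$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{maincor}]
Suppose that $\bar\rho_{E,p}$ is not surjective, and let $E_0/\Q$ be given by Theorem \ref{main}. If Serre's question has a positive answer over $\Q$, no such curve exists for large $p$.

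In any case, Theorem \ref{soa} shows that the image of $\bar\rho_{E_0,p}$ over $\Q$ is the normaliser of a non-split Cartan subgroup. The commutator subgroup of this normaliser consists of the elements of determinant $1$ in the Cartan subgroup. So every abelian quotient of odd order factors through the determinant, and the image does not shrink over $\Qi$. A quadratic twist does not change the image, because $-1$ lies in the commutator subgroup. An isogeny does not change it either, because the representation is irreducible.
\end{proof}

\appendix

\section{The proof of Lemma \ref{green}}\label{appa}

\begin{proof}[Proof of Lemma \ref{green} for $v=\infty$]
The function $G_\infty$ is superharmonic in each variable outside the support of $m_\infty$. For the lower bound we may therefore assume that $|j(y)|=|j(y')|=1$.

Let $k_t$ be the hyperbolic heat kernel of the open modular curve, minus the inverse $3/(\pi\mu)$ of its area. Writing a measure in place of a variable to denote integration, we have
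\[
G_\infty(y,y')=2\pi\int_0^\infty\big(k_t(y,y')-k_t(y,m_\infty)-k_t(m_\infty,y')+k_t(m_\infty,m_\infty)\big)\,dt .
\]
The last three terms are $\mu^{-1}$ times the corresponding terms at level one, so they contribute $O(1/N)$. We always have $k_t\ge-3/(\pi\mu)$. At time $1$, the heat kernel is bounded by that of level one, which is bounded on $|j|=1$. Selberg's bound for the spectral gap then gives $|k_t(y,y')|\ll e^{-3t/16}$ for $t\ge1$. Splitting the integral at $t=6\log N$ proves the first inequality.

The density of $\nu_\infty$ with respect to the hyperbolic measure is $2\sum(\im z)^2|\phi(z)|^2$, where $\phi$ runs over an orthonormal basis of weight $2$ cusp forms. Consider a translate of the standard fundamental domain whose cusp has width $a\le p$. Where $\eta\le a$, unit discs map to the curve with bounded multiplicity, so the density is $O(1)$ by the mean value inequality. Where $\eta\ge a$, the Fourier expansion shows that it is $\ll(\eta/a)^2e^{-4\pi\eta/a}$.

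Hence $\nu_\infty\ll j^*\sigma$, where $\sigma$ is $\min(1,p^2/\eta^2)$ times the hyperbolic measure at level one. The Green function at level one is
\[
G^1(j,j')=-\log|j-j'|+\log^+|j|+\log^+|j'|,
\]
and it is the sum of $G_\infty$ over a fibre of $j$. Using the first inequality, we conclude that
\[
\int\Big(G_\infty(y,\cdot)+C\frac{\log p}{N}\Big)d\nu_\infty\ll\log p+\int G^1(j(y),\cdot)\,d\sigma\ll\log p+\int\eta\,d\sigma\ll\log p.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{green} for $v=p$]
Normalise lengths so that $p$ has valuation $1$. We use the semistable model of a geometric component of $X(p)$ constructed by Edixhoven and Parent \cite[\S2]{ep} (see also \cite[\S\S3.1--3.2]{bmv}). Its dual graph is complete bipartite. There are $p+1$ ordinary vertices, which are the points above the Gauss point, and one vertex for each supersingular $j$-invariant. Every edge has length $O(p^{-2})$.

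Any two vertices are joined by $\gg p$ edge-disjoint paths with at most three edges. So the effective resistance $r$ between them is $O(p^{-3})$. The Green function on the graph of a probability measure $m$ supported on the vertices is
\[
\tfrac12\big(r(y,m)+r(m,y')-r(y,y')-r(m,m)\big).
\]
By the triangle inequality, it is at least $-O(p^{-3})$. It is always $O(p^{-2})$. It is $O(p^{-3})$ unless $y$ and $y'$ lie inside the same edge, because it is then affine in each variable along the edges.

The curve $X$ is the quotient of this component by a group of order $\asymp p^3/N$, and the quotient graph is a skeleton of $X$. The function $G_p/\log p$ on this skeleton is obtained by summing the above function over a fibre. It is therefore at least $-O(1/N)$ and at most $O(1)$. It is $O(1/N)$ unless the two points lie inside the same edge.

For arbitrary points, $G_p$ is at least its value at their retractions to the skeleton, with equality if one of the two points lies on the skeleton. This proves the first inequality. Finally, $\nu_p$ is $2g$ times Zhang's admissible measure \cite{zha}. It is supported on the skeleton, has total mass $2g\ll N$, and gives mass at most $2$ to each open edge. The second inequality follows.
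\end{proof}

\end{document}
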